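\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd,amsthm,enumerate}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\Kb{\overline{K}}
\def\cO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\Hom{\operatorname{Hom}}
\def\Tor{\operatorname{Tor}}
\def\Spec{\operatorname{Spec}}
\def\Ker{\operatorname{Ker}}
\def\Coker{\operatorname{Coker}}
\def\Ind{\operatorname{Ind}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Adams operations classify\\ $K(1)$-local finite loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A loop space is $K$-finite if its mod $p$ $K$-homology is finite dimensional. Such loop spaces are the analogues of $p$-compact groups at chromatic height one. For $p$ odd we classify the simply connected ones. We show that the $p$-adic $K$-theory of the classifying space is always a power series ring, that this ring with its Adams operations is a complete invariant, and that every power series ring with Adams operations occurs, subject to one explicit condition on the linear terms. Every homomorphism of such rings is induced by a loop map, so in this setting there are unstable Adams operations of all degrees. Uncountably many of these loop spaces do not come from $p$-compact groups.
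\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $G$ a simply connected compact Lie group. The $p$-adic $K$-theory of $BG$ is a power series ring carrying Adams operations $\psi^k$, and a self-map of $BG^\wedge_p$ which induces $\psi^k$ is called an unstable Adams operation. Two questions about this structure run through the homotopy theory of classifying spaces. Which rings with Adams operations come from finite loop spaces? Which homomorphisms between them come from maps? The first leads to $p$-compact groups \cite{DW} and their classification \cite{AGMV}. The second goes back to Adams and Mahmud \cite{AM}. It was settled for self-maps of simple groups by Jackowski, McClure and Oliver \cite{JMO}, and Levi and Libman \cite{LL} compared algebraic with geometric Adams operations on $p$-local compact groups. The answers involve more than $K$-theory. For example, $\psi^p$ is not induced by a map if $p$ divides the order of the Weyl group \cite{Is}.

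In this paper we answer both questions in the setting where finiteness and equivalence are themselves measured by $K$-theory. Write $K$ for $p$-complete complex $K$-theory and $\Kb=K/p$, which is a wedge of suspensions of the Morava $K$-theory $K(1)$. Both are regarded as $\ZZ/2$-graded. A loop space $G=\Omega BG$ is \emph{$K$-finite} if $\Kb_*(G)$ is finite dimensional. A \emph{$K$-equivalence} is a map inducing an isomorphism on $\Kb_*$. Two loop spaces are \emph{equivalent} if they are joined by a zigzag of loop maps which are $K$-equivalences.

The $K$-finite loop spaces are the $K(1)$-locally stably dualizable groups of Rognes \cite{Ro}, who developed their duality theory. The examples given there are $p$-compact groups and finite Postnikov systems. The search for others ran into the convergence problem for the Eilenberg--Moore spectral sequence, see \cite[Remarks 2.4.6--2.4.9]{Ro} and \cite{Ba}. We know of no earlier classification at any positive height.

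\begin{defn}\label{def_adams}
An \emph{Adams algebra} is an augmented algebra $A\cong\ZZ_p[[x_1,\dots,x_r]]$ with a continuous action of $\ZZ_p^\times$ by augmented automorphisms $\psi^k$, and with an augmented endomorphism $\psi^p$ which commutes with them and satisfies $\psi^p(x)\equiv x^p \bmod p$. Let $I$ be the augmentation ideal and $Q=I/I^2$. We call $A$ \emph{simply connected} if $Q$ has an invariant submodule $Q_+$ such that
\begin{enumerate}[(a)]
\item $Q/Q_+$ is torsion free, and $\psi^k$ acts on it as $k^2$ for all $k\in\ZZ_p^\times\cup\{p\}$;
\item every eigenvalue of $\psi^p$ on $Q_+$ has $p$-adic valuation greater than $2$.
\end{enumerate}
The eigenvalue $0$ is allowed in (b).
\end{defn}

Our first theorem determines the $K$-theory of these loop spaces.

\begin{thm}\label{thm_hodgkin}
Let $G$ be a simply connected $K$-finite loop space. Then $K^*(G)$ is an exterior algebra over $\ZZ_p$ on odd primitive classes, $K^1(BG)=0$, and $K^0(BG)$ is an Adams algebra.
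\end{thm}

The statement about $K^*(G)$ is due to Hodgkin \cite{Ho} for Lie groups, and to Lin \cite{Li} for finite loop spaces. Their proofs rest on the structure of ordinary cohomology, about which we assume nothing. Next comes the main result.

\begin{thm}\label{thm_main}
The assignment $G\mapsto K^0(BG)$ is a bijection between equivalence classes of simply connected $K$-finite loop spaces and isomorphism classes of simply connected Adams algebras.
\end{thm}

The inverse bijection is given by an explicit $2$-connected loop space $G_A$ with $K^0(BG_A)=A$. For maps into these models the Adams operations are the only obstruction.

\begin{thm}\label{thm_maps}
Let $A$ be a simply connected Adams algebra and $G$ a $2$-connected $K$-finite loop space. Then every homomorphism of Adams algebras $A\to K^0(BG)$ is induced by a map $BG\to BG_A$. In particular $BG_A$ has an unstable Adams operation of every degree $k\in\ZZ_p$.
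\end{thm}

A simply connected $p$-compact group $X$ is $2$-connected, and $K^0(BX)$ is the ring of Weyl group invariants in $K^0(BT)$ by \cite{JO}. So every admissible map, in the sense of \cite{AM}, between such groups is realised once the target is replaced by an equivalent loop space. We do not claim that the realising map is unique. The prime $2$ and non-trivial fundamental groups are not treated.

Theorem \ref{thm_hodgkin} has two quick consequences. The first is a converse, for $2$-connected spaces at height one, to the finiteness properties of $\pi$-finite spaces that underlie ambidexterity \cite{HL}. The second is an analogue of Hubbuck's torus theorem \cite{Hu}.

\begin{prop}\label{prop_acyclic}
Let $G$ be a simply connected $K$-finite loop space. If $\Kb_*(BG)$ is finite dimensional, or if $BG$ is a loop space, then $G$ is $K$-equivalent to a point.
\end{prop}

There are only finitely many simply connected $p$-compact groups of each rank. At height one this fails already in rank one.

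\begin{prop}\label{prop_exotic}
There are uncountably many pairwise inequivalent simply connected loop spaces $G$ with $\dim\Kb_*(G)=2$, none of which is $K$-equivalent, even as a space, to a space with finite mod $p$ cohomology. They can be chosen so that the dualising spectrum $S^{\mathrm{ad}\,G}$ is not a $K(1)$-local sphere of integer dimension.
\end{prop}

The last assertion confirms a possibility raised in \cite[Section 1.4]{Ro}.

The closest earlier work is Bousfield's. Extending the case of spheres \cite{MT}, he showed in \cite{Bo2} that exterior algebras with Adams operations are realised by fibres of maps between infinite loop spaces, under a regularity hypothesis on the generators. The space underlying $G_A$ is a fibre of his kind, and our condition on $Q$ is modelled on his. What we add is the delooping, and the proof that no other loop spaces exist. We need the $K$-theory of these fibres without any regularity hypothesis, so we compute it directly from his theorem on infinite loop spaces \cite{Bo1}. Imposing one equation for $\psi^k$ and one for $\psi^p$ follows a pattern familiar from $K(1)$-local ring spectra \cite{Hop}. Our treatment of the Bockstein spectral sequence adapts Browder's method of infinite implications \cite{Br}.

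The following notation is used throughout.
\begin{itemize}
\item $I(X)$ is the reduced $K^0$ of a connected pointed space, and $F_n(X)\subseteq I(X)$ consists of the classes vanishing on the $(n-1)$-skeleton.
\item $\ang{x,\xi}\in\FF_p$ is the pairing of a class in $K^*$ or $\Kb^*$ with a class in $\Kb_*$.
\item $\sigma$ is the cohomology suspension and $X\ang{n}$ is the $n$-connected cover.
\item $\ZZ_p(2)$ is $\ZZ_p$ with every $\psi^k$ acting as $k^2$.
\item $\Ind(R)$ is the module of indecomposables of an augmented algebra $R$.
\item $W$ is the group scheme of $p$-typical Witt vectors over $\FF_p$, with Frobenius $F$ and Verschiebung $V$.
\end{itemize}

Section \ref{sec_recall} collects background. In Section \ref{sec_theta} we relate power operations to Pontryagin powers, and in Section \ref{sec_hodgkin} we prove Theorem \ref{thm_hodgkin} and Proposition \ref{prop_acyclic}. The loop spaces $G_A$ are built and analysed in Section \ref{sec_model}. Theorems \ref{thm_main} and \ref{thm_maps} are proved in Section \ref{sec_class}, and Proposition \ref{prop_exotic} in Section \ref{sec_exotic}. Two appendices contain the lemmas we need on differential Hopf algebras and on Witt vectors.

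\section{Recollections of $p$-adic $K$-theory}\label{sec_recall}

The ring $K^0(X)$ is profinite, being the limit over the finite subcomplexes of $X$. It has a natural operation $\theta$ with $\psi^px=x^p+p\,\theta x$. This operation commutes with the $\psi^k$, acts linearly on $I(X)/I(X)^2$, and satisfies
\begin{equation}\label{eq_sum}
\theta\Big(\sum z_i\Big)=\sum\theta z_i-\frac1p\Big(\big(\sum z_i\big)^p-\sum z_i^p\Big).
\end{equation}
If $\rho$ is the permutation representation of $\Sigma_p$, the total power operation of the $E_\infty$-ring $K$ is
\begin{equation}\label{eq_power}
P(z)=z^p\times1+\theta z\times(p-\rho)\ \in K^0(X\times B\Sigma_p).
\end{equation}
See \cite{At} and \cite[Chapter IX]{BMMS}.

As $p$ is odd, $\Kb$ is homotopy commutative and has K\"unneth isomorphisms. For connected $X$ the coalgebra $\Kb_*(X)$ is irreducible, so a coalgebra map out of it is injective if it is injective on primitives. If $T$ is a finite abelian $p$-group and $C$ is a free $\ZZ_p$-module of finite rank, then $\Kb_*K(T,1)$ and $\Kb_*K(C,2)$ are the algebras of locally constant $\FF_p$-valued functions on $\Hom(T,\QQ/\ZZ)$ and on $C^\vee=\Hom(C,\ZZ_p)$.

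A pointed map $w\colon U\to U'$ of connected spaces has a \emph{bar spectral sequence}
\begin{equation}\label{eq_bar}
E^2=\Tor^{\Kb_*(\Omega U)}(\Kb_*(\Omega U'),\FF_p)\Longrightarrow\Kb_*(\text{fibre of }w).
\end{equation}
It is a natural, strongly convergent spectral sequence of coalgebras, and it is multiplicative if $w$ is a loop map.

We also use the Bockstein spectral sequence $(E_n,\beta_n)$ with $E_1=\Kb^*(X)$, which is multiplicative by \cite{AT}.

\begin{lem}\label{lem_bock}
If $x\in E_n$ is even then $\beta_{n+1}[x^p]=[x^{p-1}\beta_nx]$ in $E_{n+1}$.
\end{lem}

\begin{proof}
Represent $x$ by a map from $M=S^{-1}\cup_{p^n}e^0$ to the $E_\infty$-ring $K^{X_+}$. It suffices to verify the formula in the homotopy Bockstein spectral sequence of the extended power $D_pM$, and only $\pi_i$ with $i\le0$ is involved. The $p$-local spectrum $D_pM$ is $(-3)$-connected, so its Hurewicz map is bijective in degrees $i\le2p-6$, and in particular for $i\le 0$. The formula therefore follows from the same formula in ordinary homology \cite[Proposition 6.8]{Ma}.
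\end{proof}

The next result is a special case of \cite[Theorem 8.3]{Bo1}. See also the account in \cite[Section 4]{BT}.

\begin{thm}[Bousfield]\label{thm_bousfield}
Let $E$ be a $2$-connected spectrum such that $K^1(E)=0$ and $M=K^0(E)$ is torsion free, with topological basis $\{y_i\}$. Then $K^1(\Omega^\infty E)=0$, and $K^0(\Omega^\infty E)$ is the profinite power series ring over $\ZZ_p$ on the classes $\theta^jy_i$, $j\ge0$.
\end{thm}

The $y_i$ are primitive, and the polynomial ring on $y,\theta y,\theta^2y,\dots$ represents Witt vectors, with $\psi^p$ corresponding to $F$ \cite{Jo}. So for $M=\ZZ_p$ the ring $\Kb^0(\Omega^\infty E)$ represents the formal Witt group. Its Cartier dual is $W$, and the dual of $F$ is $V$ \cite{Ca}. Thus in general there is a natural isomorphism of group schemes
\begin{equation}\label{eq_witt}
\Spec\Kb_*(\Omega^\infty E)\cong W_M,\qquad W_M=W\mathbin{\widehat\otimes}_{\ZZ_p}M.
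\end{equation}
If $b$ is an endomorphism of $M$, a self-map of $\Omega^\infty E$ which pulls each $y\in M$ back to $\psi^py-by$ induces $V-b$ on $W_M$. The Lie algebra of $W_M$ is $(M/p)[[V]]$. It is the space of primitives in $\Kb^0(\Omega^\infty E)$, with $V^jy$ corresponding to $y^{p^j}$.

\section{The operation $\theta$ and Pontryagin powers}\label{sec_theta}

In this section we show that $\theta$ undoes Pontryagin $p$-th powers, and play this off against its nilpotence.

\begin{lem}\label{lem_nil}
Let $X$ be connected with $H^2(X;\ZZ_p)=0$, and let $x\in I=I(X)$. Then $\theta^nx\in pI+I^2+F_{2n+4}(X)$ for all $n\geq 0$.
\end{lem}

\begin{proof}
The class $x$ is pulled back from $BSU^\wedge_p$, so we may take $X=BSU$ and $x\in F_4$. The groups $I/F_{2m}$ are then torsion free, and $\psi^p$ acts on $F_{2m}/F_{2m+2}$ as $p^m$. Hence $\theta F_{2m}\subseteq pI+F_{2m+2}$ for $m\ge2$. Since $\theta$ is linear modulo $I^2$, the claim follows by induction.
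\end{proof}

\begin{lem}\label{lem_smash}
Let $X_1,\dots,X_n$ be connected pointed spaces with $n\ge3$, and let $\xi_i\in\Kb_0(X_i)$ be primitive. Then $\ang{\theta z,\xi_1\otimes\dots\otimes\xi_n}=0$ for all $z\in I(X_1\wedge\dots\wedge X_n)$.
\end{lem}

\begin{proof}
For any pointed space $X$, the diagonal takes a reduced class $\xi\in\Kb_0(X)$ to an element
\[
\delta(\xi)\in\pi_0(\Kb\wedge X^{\wedge p})^{h\Sigma_p},
\]
where $\Sigma_p$ acts trivially on $\Kb$. Filter this group by the skeleta of $E\Sigma_p$. The $s$-th filtration quotient is a subquotient of $H^s(\Sigma_p;\Kb_s(X^{\wedge p}))$. A homogeneous basis $\{e\}$ of the reduced homology of $X$ splits the coefficients into the lines spanned by the $e^{\otimes p}$ and modules induced from $p'$-subgroups. The line is trivial for even $e$, and is the sign module for odd $e$. Modulo $2p-2$, the cohomology of the trivial module lies in degrees $0$ and $-1$, and that of the sign module in degrees $p-2$ and $p-1$. Since $s$ has the parity of $e$, the possible positive filtrations are $s=p-2$ and certain $s\ge2p-2$.

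If $\xi$ is primitive then $\delta(\xi)$ is non-equivariantly zero, so its filtration is at least $p-2$. Now $\delta$ preserves external products, and filtrations add. So $\delta(\xi_1\otimes\xi_2)$ has filtration greater than $p-2$, and hence at least $2p-2$. Therefore $\delta(\xi)$, where $\xi=\xi_1\otimes\dots\otimes\xi_n$, has filtration greater than $2p-2$.

Put $X=X_1\wedge\dots\wedge X_n$. By \eqref{eq_power}, the equivariant map $z^{\wedge p}\colon\Sigma^\infty X^{\wedge p}\to K$ takes $\delta(\xi)$ to $\ang{\theta z,\xi}(p-\rho)\in\Kb^0(B\Sigma_p)$. The class $p-\rho$ restricts to $-t^{p-1}$ in $\Kb^0(B\ZZ/p)=\FF_p[t]/(t^p)$, which has filtration exactly $2p-2$. Hence $\ang{\theta z,\xi}=0$.
\end{proof}

\begin{lem}\label{lem_formula}
Let $G$ be a connected loop space, $x\in I(G)$, and $\xi\in\Kb_0(G)$ a primitive. Then $\ang{\theta x,\xi^p}=\ang{x,\xi}$.
\end{lem}

\begin{proof}
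Let $\mu\colon G^p\to G$ be the product. Write $\mu^*x=\sum z_S$, where $S$ runs over the non-empty subsets of $\{1,\dots,p\}$ and $z_S$ is pulled back from $G^{\wedge S}$. Thus $z_{\{i\}}$ is $x$ in the $i$-th coordinate. We evaluate \eqref{eq_sum} on $\xi^{\otimes p}$.

Each $\theta z_S$ gives zero. This is clear if $S$ is a proper subset, and otherwise it is Lemma \ref{lem_smash}. Since $\xi$ is primitive, a monomial $z_{S_1}\cdots z_{S_p}$ gives zero unless every index lies in exactly one $S_j$. This leaves only $z_{\{1\}}\cdots z_{\{p\}}$, whose coefficient is $-(p-1)!\equiv1\bmod p$. Its value is $\ang{x,\xi}^p=\ang{x,\xi}$.
\end{proof}

\begin{prop}\label{prop_theta}
Let $G$ be a connected loop space with $H^2(G;\ZZ_p)=0$. Let $\xi\in\Kb_0(G)$ be a primitive whose powers $\xi^{p^n}$ span a finite dimensional space. Then $\ang{x,\xi}=0$ for all $x\in I(G)$.
\end{prop}

\begin{proof}
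The $\xi^{p^n}$ are primitive, so $\ang{x,\xi}=\ang{\theta^nx,\xi^{p^n}}$ for all $n$ by Lemma \ref{lem_formula}. They annihilate $pI+I^2$, and they all come from one finite subcomplex of $G$. By Lemma \ref{lem_nil} the right hand side vanishes for large $n$.
\end{proof}

\section{The $K$-theory of a $K$-finite loop space}\label{sec_hodgkin}

Throughout this section $G$ is a simply connected $K$-finite loop space. The $\ZZ_p$-module $K^*(G)$ is finitely generated. Each page $E_n$ of the Bockstein spectral sequence is a finite dimensional, local, graded commutative differential Hopf algebra, and $\beta_n=0$ for large $n$.

\begin{lem}\label{lem_h2}
$H^2(G;\ZZ_p)=\Hom(\pi_2G,\ZZ_p)=0$.
\end{lem}

\begin{proof}
A non-zero class is primitive, so the associated line bundle class $L\in K^0(G)$ is grouplike. Restriction to a $2$-sphere shows that the powers of $L$ are distinct in $K^*(G)\otimes\QQ$. But a finite dimensional Hopf algebra has only finitely many grouplike elements.
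\end{proof}

\begin{lem}\label{lem_lift}
Modulo decomposables, every element of $\Kb^0(G)$ is the reduction of an element of $K^0(G)$.
\end{lem}

\begin{proof}
Suppose that $\beta_n$ takes some even class to an indecomposable of $E_n$. By Lemma \ref{lem_tower} there is an even $x\in E_n$ such that $[x^{p-1}\beta_nx]$ is indecomposable in $E_{n+1}$. This class is $\beta_{n+1}[x^p]$ by Lemma \ref{lem_bock}, so $\beta_{n+1}$ has the same property. By induction all later differentials are non-zero, which is impossible.

Lemma \ref{lem_cycles} therefore applies on every page: each even element of $E_n$ is a cycle plus a decomposable. Decomposables of $E_n$ are represented by decomposables of $E_1$. By induction on $n$, each even element of $E_1$ is a permanent cycle plus a decomposable.
\end{proof}

We can now prove Theorem \ref{thm_hodgkin} in a slightly more precise form.

\begin{thm}\label{thm_hodgkin_sec}
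We have $K^1(BG)=0$ and $K^0(BG)\cong\ZZ_p[[x_1,\dots,x_r]]$, and $K^*(G)$ is the exterior algebra over $\ZZ_p$ on $\sigma x_1,\dots,\sigma x_r$. The operation $\theta$ is topologically nilpotent on $I(BG)/I(BG)^2$.
\end{thm}

\begin{proof}
By Lemma \ref{lem_h2} and Proposition \ref{prop_theta}, an even primitive of $\Kb_*(G)$ annihilates all integral classes. By Lemma \ref{lem_lift} it is zero. So $\Kb^*(G)$ is generated by odd classes, and has dimension at most $2^r$, where $r$ is the dimension of the space of odd primitives in $\Kb_*(G)$. These primitives anticommute, because their brackets are even primitives. The exterior algebra on them injects into $\Kb_*(G)$, and so is all of it.

The bar spectral sequence for $\Kb_*(BG)$ is then a divided power coalgebra on $r$ even classes, and collapses. Dually $\Kb^*(BG)$ is a power series ring on $r$ even classes, which suspend to generators of $\Kb^*(G)$. Since $\Kb^1(BG)=0$, the ring $K^*(BG)$ is even and torsion free, and is the power series ring on lifts $x_i$ of these classes. The integral classes $\sigma x_i$ generate $\Kb^*(G)$, so $K^*(G)$ is torsion free and exterior on them. Finally, $F_n(BG)$ lies in the open subgroup $pI+I^2$ of $I$ for large $n$, by compactness. The last claim follows from Lemma \ref{lem_nil}.
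\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_acyclic}]
We must show that $r=0$. This is clear if $\Kb^*(BG)$ is finite dimensional. In any case, the primitives of $\Kb_0(BG)$ form an $r$-dimensional space dual to the span of the $x_i$. If $BG$ is a loop space, they vanish by Proposition \ref{prop_theta}.
\end{proof}

\section{The loop space of an Adams algebra}\label{sec_model}

In this section $A=\ZZ_p[[x_1,\dots,x_r]]$ is an Adams algebra for which $\theta=\psi^p/p$ is topologically nilpotent on $Q$. This holds if $A$ is simply connected, and also for the algebras in Theorem \ref{thm_hodgkin_sec}. We construct $G_A$ and study $\Kb_*(G_A)$, which in this generality need not be finite dimensional.

\subsection{The construction}
Fix a topological generator $g$ of $\ZZ_p^\times$. Write $x=(x_1,\dots,x_r)$ and
\[
\psi^gx=f(x),\qquad\theta x=h(x),\qquad\dot f(x,y)=\frac{f(x^p+py)-f(x)^p}{p},
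\]
with powers taken coordinatewise. These are $r$-tuples of power series over $\ZZ_p$ without constant terms. Let the matrices $a$ and $b$ be the linear parts of $f$ and $h$. They describe $\psi^g$ and $\theta$ on $Q$, and the linear part of $\dot f$ is $ay$. For any connected $Z$ and $u\in I(Z)^r$ we have $\theta f(u)=\dot f(u,\theta u)$. Since $\psi^g$ and $\theta$ commute on $A$, we also have $h(f(x))=\dot f(x,h(x))$.

The space $B=BU^\wedge_p$ represents $I(-)$. Choose pointed maps $\psi^g,\theta,f,h\colon B^r\to B^r$ and $\dot f\colon B^{2r}\to B^r$ representing these operations. For $e=\theta$ and for $e=h$, the identities above allow us to choose pointed homotopies
\begin{equation}\label{eq_htpy}
\psi^g\circ e\simeq e\circ\psi^g,\qquad e\circ f\simeq\dot f\circ(1,e).
\end{equation}

Let $Y$ be the space of pairs $(u,\alpha)$, where $u\in B^r$ and $\alpha$ is a path from $\psi^g(u)$ to $f(u)$. Let $\dot Y\to Y$ be the fibration whose fibre over $(u,\alpha)$ consists of the pairs $(v,\gamma)$, where $v\in B^r$ and $\gamma$ is a path from $\psi^g(v)$ to $\dot f(u,v)$. For $e=\theta,h$ there is a section $s_e$: take $v=e(u)$, and let $\gamma$ be the path $e(\alpha)$ prolonged at its two ends by \eqref{eq_htpy}.

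\begin{defn}
Let $X$ be the base point component of the space of pairs consisting of a point $y\in Y$ and a path from $s_\theta(y)$ to $s_h(y)$ in the fibre over $y$. Set $BG_A=X\ang{3}$ and $G_A=\Omega BG_A$.
\end{defn}

The higher homotopy groups of $X$ are finitely generated $\ZZ_p$-modules. The projection $u\colon X\to B^r$ gives classes $u_i\in I(X)$ with $\psi^gu=f(u)$ and $\theta u=h(u)$. So $x\mapsto u$ is a homomorphism $A\to K^0(X)$ which commutes with $\theta$ and, by continuity, with all $\psi^k$.

\begin{lem}\label{lem_universal}
Let $Z$ be connected with $K^1(Z)=0$, and let $z\in I(Z)^r$ satisfy $\psi^gz=f(z)$ and $\theta z=h(z)$. Then some pointed map $Z\to X$ pulls $u$ back to $z$.
\end{lem}

\begin{proof}
The first equation lifts $z\colon Z\to B^r$ to $Y$. By the second, the two resulting lifts to $\dot Y$ have the same component $v$ after a fibrewise homotopy. Their components $\gamma$ then differ by a pointed map $Z\to\Omega B^r$, which is null homotopic.
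\end{proof}

\subsection{The $K$-homology of $G_A$}
Let $E$ be the fibre of the map of spectra $\psi^g-a\colon K^r\to K^r$. Recall that $K^1(K)=0$ and that $K^0(K)$ is the completed group ring $\Gamma=\ZZ_p[[\ZZ_p^\times]]$. The map $g-a$ is injective on $\Gamma^r$ with cokernel $Q$. Hence $K^1(E)=0$ and $K^0(E)=Q$, and $K^0(K^r)\to K^0(E)$ is the action map $\Gamma\otimes Q\to Q$. These groups do not change on passing to connected covers.

Let $\Phi$ be the fibre of $\dot Y\to Y$. Looping kills decomposable operations, so $\Omega Y$ and $\Omega\Phi$ are both equivalent to $\Omega^{\infty+1}E$ as pointed spaces over $\Omega B^r$. The fibre of $X\to Y$ is $\Omega\Phi$, up to components. The connecting map $w\colon\Omega Y\to\Omega\Phi$ is the difference of $\Omega s_\theta$ and $\Omega s_h$, so it covers the self-map $\Omega(\theta-b)$ of $\Omega B^r$. Its kernel on $\pi_3$ is
\[
C=\{v\in\pi_4B^r: av=g^2v,\ bv=pv\}=\Hom_\psi(Q,\ZZ_p(2)),
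\]
the module of homomorphisms which commute with all Adams operations.

Let $Y_C$ and $B_C$ be the $3$-connected covers of $Y$ and $B^r$, with $\pi_4$ cut down to $C$. Then $G_A$ is the fibre of the top row in the square
\begin{equation}\label{eq_square}
\begin{CD}
\Omega Y_C @>w>> (\Omega\Phi)\ang{3}\\
@VVV @VVV\\
\Omega B_C @>{\Omega(\theta-b)}>> (\Omega B^r)\ang{3}.
\end{CD}
\end{equation}
The square commutes up to homotopy, because $\Omega Y_C$ is $2$-connected. Its bottom row is a loop map, although its top row need not be.

Put $R=\Kb_*(\Omega^2Y_C)$ and $S=\Kb_*(Z)$, where $Z=(\Omega^{\infty+2}E)\ang{2}$ is the loop space of $(\Omega\Phi)\ang{3}$. By \eqref{eq_witt}, $\Spec S=W_Q$. The space $Z$ is also the $2$-connected cover of $\Omega^2Y_C$, so there is a fibre sequence of loop maps
\[
K(C,1)\to Z\to\Omega^2Y_C\to K(C,2).
\]
The bar spectral sequence of the first three terms is even. Hence $R$ is even and $S\to R$ is injective, and therefore faithfully flat. The bar spectral sequence of the last three terms now gives an exact sequence of group schemes
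\begin{equation}\label{eq_cover}
0\to C^\vee\to\widetilde W_Q\to W_Q\to0,\qquad\widetilde W_Q=\Spec R.
\end{equation}
This is a pro-\'etale cover, so $\widetilde W_Q$ is reduced and has the same Lie algebra as $W_Q$.

Under Bott periodicity $\sigma^2\theta=\psi^p\sigma^2$. So $\Omega w$ pulls $y\in Q\subseteq K^0(Z)$ back to $\psi^py-by$, and it induces a homomorphism $\varphi\colon W_Q\to\widetilde W_Q$ lifting $V-b$.

\begin{defn}\label{def_N}
Let $N(Q)$ be the kernel of $V-b$ on $W_Q$, and let $N'(Q)\subseteq N(Q)$ be the kernel of $\varphi$.
\end{defn}

By \eqref{eq_cover}, $N(Q)/N'(Q)$ embeds in $C^\vee$. By Theorem \ref{thm_bousfield}, the formula $y\mapsto\psi^py-by$ determines $\varphi$. It follows that $N'(Q)$ depends only on the module $Q$ with its operations. For the same reason, a homomorphism $Q\to L$ of such modules carries $N'(Q)$ into $N'(L)$: it is induced by a map between the corresponding spectra $E$, and this map respects the subgroups $C$.

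\begin{prop}\label{prop_compute}
Write $N'=N'(Q)$.
\begin{enumerate}[\rm (i)]
\item The coordinate ring $\cO(N')$ is a Hopf subalgebra of $\Kb_*(G_A)$, and the odd primitives of $\Kb_*(G_A)$ span a space of dimension at most $r$.
\item If $N'=0$ then $\dim\Kb_*(G_A)=2^r$, and $\sigma u_1,\dots,\sigma u_r$ are linearly independent in $\Kb^1(G_A)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the bar spectral sequence of the top row of \eqref{eq_square}.

\noindent{\bf Step 1.} (\emph{The $E^2$-term}). Let $R'$ be the Hopf kernel and $R''$ the image of $(\Omega w)_*\colon R\to S$. Both are reduced, hence are unions of smooth Hopf algebras. Therefore $\Tor^{R'}(\FF_p,\FF_p)$ is the exterior algebra $\Lambda(\omega)$ on
\[
\omega=\Ind(R')=\Ker\big(\Ind(R)\to\Ind(R'')\big).
\]
Since $R$ is flat over $R'$ and $S$ is flat over $R''$, change of rings gives a natural isomorphism of Hopf algebras
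\[
E^2=\Tor^R(S,\FF_p)\cong\cO(N')\otimes\Lambda(\omega),
\]
with $\cO(N')$ in filtration $0$ and $\omega$ in filtration $1$. The map $\Ind(R)\to\Ind(S)$ is dual to $V-b$ on $(Q/p)[[V]]$. As $b$ is nilpotent modulo $p$, the cokernel of $V-b$ is $Q/p$, with basis the classes $\sigma^2u_i$. Thus $\dim\omega\le r$. If $N'=0$ then $R''=S$, and $\omega$ is dual to the span of the $\sigma^2u_i$.

\noindent{\bf Step 2.} (\emph{Collapse}). The same description of $E^2$ holds for the bottom row of \eqref{eq_square}, with $(\Gamma\otimes Q,1\otimes b)$ in place of $(Q,b)$ and with the same $C$. Call the result $\cO(N'_1)\otimes\Lambda(\omega_1)$. That spectral sequence is multiplicative and generated in filtrations $0$ and $1$, so it collapses.

The map $\Gamma\otimes Q\to Q$ has the section $q\mapsto1\otimes q$, which commutes with $b$. Hence $W_{\Gamma\otimes Q}\to W_Q$ is surjective on Lie algebras, so that $\omega\to\omega_1$ is injective. It is also split surjective on the kernels of $V-b$. The cover \eqref{eq_cover} for the bottom row is pulled back from the one for the top row, so $N'_1\to N'$ is split surjective as well. Thus our $E^2$-term injects into that of the bottom row, and our spectral sequence collapses.

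\noindent{\bf Step 3.} (\emph{Conclusion}). The lowest filtration $\cO(N')$ is the image of the homomorphism induced by $Z\to G_A$. This is a loop map, obtained from the fibre inclusion of $BG_A\to Y_C$, so its image is a Hopf subalgebra. The leading term of an odd primitive is an odd primitive of $E^\infty$, and so lies in $\omega$. This proves (i). If $N'=0$ then $E^\infty=\Lambda(\omega)$ has dimension $2^r$. The map $G_A\to\Omega Y_C$ takes the classes of filtration one to the homology suspensions of the elements of $\omega$. They therefore pair perfectly with the $\sigma u_i$, which proves (ii).
\end{proof}

\section{Existence and uniqueness}\label{sec_class}

We first compare a given loop space with the model built from its $K$-theory.

\begin{lem}\label{lem_compare}
Let $G$ be a simply connected $K$-finite loop space and $A=K^0(BG)$. There are loop maps $G\leftarrow G'\to G_A$ such that the first is a $K$-equivalence, $G'$ is simply connected, and $x_i$ and $u_i$ have the same image in $K^0(BG')$.
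\end{lem}

\begin{proof}
Theorem \ref{thm_hodgkin_sec} and Lemma \ref{lem_universal} give a map $BG\to X$ pulling $u$ back to $x$. By Lemma \ref{lem_h2}, the image $T$ of $\pi_3BG$ in $\pi_3X$ is finite. Let $BG'$ be the fibre of $BG\to K(T,3)$. It is $2$-connected, and its map to $X$ vanishes on $\pi_3$, so that map lifts to $BG_A$.

Let $D$ be the image of $\Kb_*K(T,1)$ in $\Kb_*(G')$. Since $\Kb_*K(T,1)$ is semisimple, \eqref{eq_bar} gives $\Kb_*(G)=\Kb_*(G')\otimes_D\FF_p$. An irreducible Hopf algebra is free over any Hopf subalgebra \cite{Ra}, so $G'$ is $K$-finite. By Theorem \ref{thm_hodgkin_sec}, $\Kb_*(G')$ has no even primitives. Hence $D=\FF_p$.
\end{proof}

\begin{prop}\label{prop_vanish}
If $G$ is a simply connected $K$-finite loop space and $A=K^0(BG)$, then $N'(Q)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_compare} we may assume that there is a loop map $G\to G_A$ pulling $\sigma u_i$ back to $\sigma x_i$. The primitive classes $\sigma u_i$ generate a Hopf subalgebra of $\Kb^*(G_A)$ which maps isomorphically to $\Kb^*(G)$. Dually, $\Kb_*(G)$ is a Hopf algebra retract of $\Kb_*(G_A)$. So
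\[
\Kb_*(G_A)\cong D\otimes\Kb_*(G)
\]
as a coalgebra and as a right $\Kb_*(G)$-module, where $D$ is the Hopf kernel of the retraction. The second factor already has $r$ independent odd primitives. By Proposition \ref{prop_compute}(i), $D$ has none, and is therefore even.

Let $G_A/G$ be the fibre of $BG\to BG_A$. By \eqref{eq_bar}, $\Kb_*(G_A/G)\cong D$. Since this is even, every class in $\Kb^0(G_A/G)$ is integral. Pulling back to $G_A$, we see that every non-zero even primitive of $\Kb_*(G_A)$ pairs non-trivially with some element of $I(G_A)$.

Suppose that $N'(Q)\ne0$. Then $\cO(N'(Q))$ contains a non-zero even primitive. It generates a finite dimensional subalgebra by Lemma \ref{lem_witt}(i). As $G_A$ is $2$-connected, this contradicts Proposition \ref{prop_theta}.
\end{proof}

\begin{prop}\label{prop_criterion}
Let $A$ be as in Section \ref{sec_model}. Then $N'(Q)=0$ if and only if $A$ is simply connected.
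\end{prop}

\begin{proof}
By the slopes of $Q$ we mean the valuations of the eigenvalues of $b=\psi^p/p$, counted with multiplicity.

Suppose that $N'(Q)=0$, so that $N(Q)$ embeds in $C^\vee$. By Lemma \ref{lem_witt}(iii), no slope is less than $1$. Let $Q_+$ be the intersection of $Q$ with the summand of $Q\otimes\QQ$ on which the slopes exceed $1$. By Lemma \ref{lem_witt}(i), the rank of $Q/Q_+$ equals that of $N(Q)(\overline{\FF}_p)$, which is at most the rank of $C$. Every element of $C=\Hom_\psi(Q,\ZZ_p(2))$ vanishes on $Q_+$. Hence $Q/Q_+$ embeds in a sum of copies of $\ZZ_p(2)$, and $A$ is simply connected.

Conversely, suppose that $A$ is simply connected, and put $L=Q/Q_+\cong\ZZ_p(2)^s$. This is the module of indecomposables of $K^0(BSU(2)^s)$, so $N'(L)=0$ by Proposition \ref{prop_vanish}. Thus $N'(Q)$ lies in the kernel $W_{Q_+}$ of $W_Q\to W_L$, and hence in $N(Q_+)$. The latter is zero by Lemma \ref{lem_witt}(ii).
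\end{proof}

We now restate and prove Theorem \ref{thm_main}.

\begin{thm}\label{thm_main_sec}
\begin{enumerate}[\rm (i)]
\item If $A$ is a simply connected Adams algebra, then $G_A$ is $K$-finite and $A\to K^0(BG_A)$ is an isomorphism.
\item If $G$ is a simply connected $K$-finite loop space, then $A=K^0(BG)$ is a simply connected Adams algebra and $G$ is equivalent to $G_A$.
\item Equivalent loop spaces have isomorphic Adams algebras.
\end{enumerate}
\end{thm}

\begin{proof}
(i) By Propositions \ref{prop_criterion} and \ref{prop_compute}(ii), $\Kb_*(G_A)$ has dimension $2^r$ and the $\sigma u_i$ are independent modulo $p$. By Theorem \ref{thm_hodgkin_sec}, $K^0(BG_A)$ is a power series ring in $r$ variables. The $u_i$ are independent modulo $p$ and decomposables, so they may be taken as the variables.

(ii) The first claim follows from Propositions \ref{prop_vanish} and \ref{prop_criterion}. By (i) and Theorem \ref{thm_hodgkin_sec}, the map $G'\to G_A$ of Lemma \ref{lem_compare} takes exterior generators to exterior generators. So it is a $K$-equivalence.

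(iii) By \eqref{eq_bar}, a loop map which is a $K$-equivalence induces a $K$-equivalence of classifying spaces, and hence an isomorphism on $K^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_maps}]
By Theorem \ref{thm_hodgkin_sec}, $K^*(BG)$ is even and torsion free. The given homomorphism therefore commutes with $\theta$, and Lemma \ref{lem_universal} realises it by a map $BG\to X$. This lifts to $BG_A$ because $BG$ is $3$-connected. For the last assertion take $G=G_A$. If $k=p^jl$ with $l$ a unit, then $\psi^k=(\psi^p)^j\psi^l$ is an endomorphism of the Adams algebra $A$. For $k=0$ take the constant map.
\end{proof}

\section{Loop spaces which are not $p$-compact}\label{sec_exotic}

Theorem \ref{thm_main} reduces the construction of examples to writing down commuting power series.

\begin{proof}[Proof of Proposition \ref{prop_exotic}]
Let $\chi\colon\ZZ_p^\times\to\ZZ_p^\times$ be the Teichm\"uller character. For $c\in p^3\ZZ_p$ let $A_c=\ZZ_p[[x]]$, with
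\[
\psi^px=x^p+cx,\qquad\psi^kx=\chi(k)x\quad(k\in\ZZ_p^\times).
\]
These operations commute because $\chi^p=\chi$. So $A_c$ is a simply connected Adams algebra, with $Q_+=Q$. Let $G$ be the corresponding loop space. Its reduced $K$-theory is $K^{-1}(G)=\ZZ_p\cdot\sigma x$, on which $\psi^p=c$ and $\psi^k=\chi(k)$. Distinct values of $c$ therefore give spaces which are not $K$-equivalent. If a space has finite mod $p$ cohomology, the eigenvalues of $\psi^g$ on $K^{-1}\otimes\QQ$ are of the form $g^d$ with $d\ge1$. None of these equals $\chi(g)$.

The spectrum $S^{\mathrm{ad}\,G}$ is invertible, and $DG_+\wedge S^{\mathrm{ad}\,G}\simeq\Sigma^\infty G_+$ holds $K(1)$-locally \cite[Theorems 3.1.4 and 3.3.4]{Ro}. Let $\mathcal L$ and $\mathcal S$ be the reduced $K$-cohomology of $G$ and of $S^{\mathrm{ad}\,G}$, regarded as invertible graded $K^*$-modules with an action of $\ZZ_p^\times$. Then $\mathcal S\oplus\mathcal S\mathcal L^{-1}\cong K^*\oplus\mathcal L$. If $\mathcal S$ were even we would get $\mathcal L^2\cong K^*$. In degree $-2$ this says that $\chi(k)^2=k$, which is false. Hence $\mathcal S\cong\mathcal L$. The action on $K^{-1}(S^{2d-1})$ is by $k^d$, which differs from $\chi$ for every $d\in\ZZ$. So $S^{\mathrm{ad}\,G}$ is not a sphere of integer dimension.
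\end{proof}

\appendix

\section{Differential Hopf algebras}

Let $H$ be a finite dimensional, $\ZZ/2$-graded, graded commutative Hopf algebra over $\FF_p$ whose augmentation ideal $\m$ is nilpotent. Let $\beta$ be an odd differential which is a derivation and a coderivation, and let $d$ be the dual differential on $H^*$. We call an element of $\m$ indecomposable if it is not in $\m^2$. Thus $\beta$ takes some even element to an indecomposable if and only if $d$ is non-zero on some odd primitive.

\begin{lem}\label{lem_tower}
If $d$ is non-zero on some odd primitive, then there is an even $x\in H$ such that the class of $x^{p-1}\beta x$ is indecomposable in the cohomology of $(H,\beta)$.
\end{lem}

\begin{proof}
Let $\zeta$ be an odd primitive with $\xi=d\zeta\ne0$. Since $\xi$ is primitive, its minimal polynomial has the form $\mu(T)=\sum a_iT^{p^i}$. Multiplication $\FF_p[\xi]\otimes\Lambda(\zeta)\to H^*$ is a map of differential coalgebras. Its dual is a map of differential algebras $H\to S\otimes\Lambda(e)$, which is surjective on even parts. Here $S=\FF_p[\xi]^*$, and the differential is $s\mapsto\pm(\partial s)e$, where the derivation $\partial$ is dual to multiplication by $\xi$.

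The cohomology of the target is $\FF_p\oplus(\Coker\partial)e$, whose augmentation ideal has square zero. So it suffices to find $x\in S$ with $x^{p-1}\partial x\notin\partial S$. The map $x\mapsto x^{p-1}\partial x$ is additive modulo $\partial S$ and Frobenius semilinear, so we may extend scalars to $\overline{\FF}_p$. Let $\epsilon$ be the augmentation and $\nu(T)=\mu(T)/T$. The functional $\epsilon\circ\nu(\partial)$ vanishes on $\partial S$.

If $a_0\ne0$, then $\mu$ has a root $\alpha\ne0$. Let $x$ be the character $\xi\mapsto\alpha$. Then $\partial x=\alpha x$ and $x^p=1$. So $x^{p-1}\partial x=\alpha$, on which the functional takes the value $a_0\alpha\ne0$.

If $a_0=0$, write $\mu=\lambda^p$ with $\lambda$ additive, and let $\partial_1=\lambda(\partial)$. This is a derivation, and $S$ is free over $\overline{\FF}_p[\partial_1]/(\partial_1^p)$. So there is $x$ with $\partial_1x=1$. Then $\partial_1\partial x=0$, and $\partial_1^{p-1}(x^{p-1}\partial x)=-\partial x$. As $\nu=(\lambda/T)\lambda^{p-1}$, we get $\nu(\partial)(x^{p-1}\partial x)=-\partial_1x=-1$.
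\end{proof}

\begin{lem}\label{lem_cycles}
If $d$ vanishes on all odd primitives, then every even element of $H$ is congruent modulo $\m^2$ to a cycle.
\end{lem}

\begin{proof}
A primitive $\eta\in H^*$ gives derivations $L_\eta=(1\otimes\eta)\Delta$ and $R_\eta=(\eta\otimes1)\Delta$ of $H$. Their graded commutators satisfy
\[
[L_\eta,R_{\eta'}]=0,\quad[R_\eta,R_{\eta'}]=\pm R_{[\eta,\eta']},\quad[\beta,L_\eta]=\pm L_{d\eta},\quad[\beta,R_\eta]=\pm R_{d\eta}.
\]
For a homogeneous basis $\{\eta_i\}$ of the primitives, the $R_i=R_{\eta_i}$ form an $H$-basis of the module of derivations. Let $\eta_1,\dots,\eta_n$ be the odd basis elements, and choose odd $t_j\in H$ with $\ang{t_j,\eta_i}=\delta_{ij}$. By Nakayama's lemma the ideal $J=(t_1,\dots,t_n)$ contains all odd elements.

We claim that an odd element $c$ killed by $L_{\eta_1},\dots,L_{\eta_n}$ is zero. The matrix $(L_{\eta_i}t_j)$ is invertible, so there are derivations $\partial_i$ with $\partial_it_j=\delta_{ij}$ and $\partial_ic=0$. Suppose that $c\in J^m$ with $m\ge1$, and write $c=\sum_{|U|=m}t_Uc_U$, where $t_U=\prod_{j\in U}t_j$. Applying $\prod_{i\in U}\partial_i$ shows that $c_U\in J$. So $c\in J^{m+1}$, and the claim follows since $J$ is nilpotent.

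Write $\beta=\sum c_iR_i$. For odd $\eta$ the relation $[L_\eta,\beta]=0$ gives $L_\eta c_i=0$. By the claim the odd coefficients vanish, so only odd $\eta_i$ occur. After a change of basis, $\beta=\sum_{i\le s}c_iR_i$ with $c_1,\dots,c_s$ linearly independent over $\FF_p$. For odd $\eta$ we have
\[
0=[R_\eta,\beta]=\sum_{i\le s}R_\eta(c_i)R_i\pm\sum_{i\le s}c_iR_{[\eta,\eta_i]}.
\]
The first sum involves only odd primitives and the second only even ones. Hence $[\eta,\eta_i]=0$ for $i\le s$. In particular $R_1,\dots,R_s$ anticommute and have square zero.

For even $x\in H$ put $\pi(x)=R_1\cdots R_s(t_s\cdots t_1x)$. It is killed by $R_1,\dots,R_s$, and hence by $\beta$. By the Leibniz rule $\pi(x)\equiv\pi(1)x\bmod J$, and $\pi(1)$ is a unit. So $\pi(1)^{-1}\pi(x)$ is a cycle which differs from $x$ by an even element of $J$. Such an element lies in $\m^2$.
\end{proof}

\section{The kernel of $V-b$ on Witt vectors}

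Let $Q$ be a free $\ZZ_p$-module of finite rank with a topologically nilpotent endomorphism $b$. Its slopes, the valuations of the eigenvalues of $b$, lie in $(0,\infty]$. Let $N(Q)$ be the kernel of $V-b$ on $W_Q$.

\begin{lem}\label{lem_witt}
\begin{enumerate}[\rm (i)]
\item $N(Q)$ is an inverse limit of finite group schemes. The rank of the $\ZZ_p$-module $N(Q)(\overline{\FF}_p)$ is the number of slopes equal to $1$.
\item If all slopes are greater than $1$, then $N(Q)=0$.
\item If some slope is less than $1$, then $N(Q)$ does not embed in a constant profinite group scheme.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Over an algebraically closed field the equation $Vx=bx$ says that $x$ is fixed by $p^{-1}bF$. By the Dieudonn\'e--Manin classification \cite[Chapter IV]{De}, the solutions form a $\ZZ_p$-module of the stated rank, and are all defined over $\overline{\FF}_p$. So every point of $N(Q)$ is algebraic, and every quotient of finite type has dimension zero.

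(ii) For large $n$ we have $b^n=p^{n+1}c$, with $c$ an endomorphism of $Q$. Over an $\FF_p$-algebra $p=VF$, so a point $x$ of $N(Q)$ satisfies $V^nx=b^nx=V^{n+1}F^{n+1}cx$. As $V$ is injective, $x=VF^{n+1}cx$. By iteration $x$ lies in the image of every power of $V$, so $x=0$.

(iii) Passing to a saturated submodule, we may assume that $Q\ne0$ and that all slopes lie in $[\lambda,1)$ for some $\lambda>0$. Then $(pb^{-1})^n\to0$, so there is a non-zero $v\in pQ$ such that $v_n=(pb^{-1})^nv$ lies in $Q$ for all $n\geq 0$. The valuation $e_n$ of $v_n$ tends to infinity. Since $b^nv_n=p^nv$, we also have $e_n\le(1-\lambda)n+O(1)$.

Let $R^\flat=\FF_p[\tau^{1/p^\infty}]$ and $R=R^\flat/(\tau^p)$, and consider
\[
x=\sum_{n\ge0}[\tau^{1/p^n}]\otimes v_n\ \in W(R^\flat)\otimes Q.
\]
From $V[\tau^{1/p^n}]=p[\tau^{1/p^{n+1}}]$ we get $Vx=bx-[\tau]\otimes bv$. In $W(R)$ we have $p[\tau]=V[\tau^p]=0$. So $x$ defines a point of $N(Q)$ over the local ring $R$, and this point vanishes over the residue field. It remains to show that it is non-zero over $R$.

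For $\varepsilon>0$ use the Gauss valuation \cite[Section 1.4]{FF}
\[
\nu_\varepsilon\Big(\sum p^m[a_m]\Big)=\min_m\big(\operatorname{ord}_\tau a_m+\varepsilon m\big)
\]
on $W(R^\flat)$, extended to $W(R^\flat)\otimes Q$ by means of a basis of $Q$. Put $\ell=\log_p(1/\varepsilon)$. An element of the kernel of $W(R^\flat)\to W(R)$ has $\operatorname{ord}_\tau a_m\ge p^{-m}=\varepsilon p^{\ell-m}\ge\varepsilon(\ell-m)$, so its valuation is at least $\varepsilon\ell$. For irrational $\varepsilon$, the terms of $x$ have the distinct valuations $p^{-n}+\varepsilon e_n$, and $\nu_\varepsilon(x)$ is the least of them. Taking $n=\lceil\ell\rceil$ gives $\nu_\varepsilon(x)\le\varepsilon\big((1-\lambda)\ell+O(1)\big)$. This is less than $\varepsilon\ell$ for small $\varepsilon$, so $x$ is not in the kernel.
\end{proof}

\end{document}
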